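\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Aff{{\mathbb A}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\Gal{\mathrm{Gal}}
\def\Aut{\mathrm{Aut}}
\def\Sp{\mathrm{Sp}}
\def\GSp{\mathrm{GSp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title[Specialization of torsion points]
{Specialization of torsion points on subvarieties and curves
without torsion packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Notations and Statements}

By a theorem of N\'eron \cite{Neron}, a non-torsion section of a
family of abelian varieties over a number field remains
non-torsion in many fibers. Masser \cite{Masser} proved that the
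exceptions are very scarce: those of bounded degree and
logarithmic height at most $h$ lie on a hypersurface whose degree
is bounded by a power of $h$.

Now replace the section by a family $\cX$ of subvarieties of
arbitrary dimension in a family of $g$-dimensional abelian
varieties. Raynaud's theorem \cite{Raynaud} (the Manin--Mumford
conjecture) describes the torsion points on each fiber of $\cX$,
and one may ask how often a fiber has torsion points that do not
come from the generic one. Strong results are known when the total
space $\cX$ is small. The theorem of Gao and Habegger \cite{GH}
requires $\dim\cX<g$, and the height inequality of Dimitrov, Gao
and Habegger \cite{DGH} concerns non-degenerate subvarieties,
which have $\dim\cX\le g$. The universal families of curves are
far outside this range. For these, Poonen and Stoll
\cite[Th.~7.1]{PS} determined the torsion points on the generic
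hyperelliptic curve of odd degree.

In this paper we answer the question by extending Masser's estimate,
for torsion points, to every $\cX$. We also control the generic
torsion points when the monodromy is big. In particular, on almost
all plane curves of a given degree $\ge4$ over $\Q$, no two
distinct algebraic points differ by a torsion divisor class.

Let $K$ be a number field, $K_a$ its algebraic closure and
$\Gal(K)$ its absolute Galois group. Let $S\subset\P^N$ be a
smooth absolutely irreducible quasi-projective $K$-variety,
$\cA\to S$ an abelian scheme of relative dimension $g$, and
$\cX\subset\cA$ a closed $K$-subvariety. For $s\in S(K_a)$ we
write $\cA_s$ and $\cX_s$ for the fibers and call $[K(s):K]$ the
degree of $s$. We write $\cA[n]$ for the kernel of multiplication
by $n$; it is finite and \'etale over $S$.

A torsion point $t\in\cX_s(K_a)$ of order $n$ lies on exactly one
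irreducible component of $\cA[n]$ over $K_a$. We call $t$
{\sl persistent} if this component lies in $\cX$, and
{\sl sporadic} otherwise. Thus $t$ is persistent if and only if it
extends, over an \'etale neighborhood of $s$, to a torsion section
that lies in $\cX$. Equivalently, $t$ is a specialization of a
torsion point of the geometric generic fiber of $\cX$. We call $s$
{\sl exceptional} if $\cX_s$ has a sporadic torsion point. No
restriction is imposed on the order of this point or on its field
of definition.

\begin{thm}
\label{main} For every positive integer $d$ there is a constant
$\kappa$, depending only on $d$ and the family, with the following
property. For every real $x\ge2$ there is a hypersurface in $\P^N$
over $K_a$ of degree at most $x^{\kappa}$ that does not contain
$S$, but contains every exceptional point $s$ of degree $\le d$
such that $\cA_s$ has good reduction at some place of $K(s)$ of
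residue characteristic $\le x$.
\end{thm}

The deep ingredient of the proof is the uniform Manin--Mumford
theorem of Gao, Ge and K\"uhne \cite{GGK}, which is recalled in
Section 2. It bounds the number of torsion cosets in a fiber,
though not their orders.

\begin{cor}
\label{count} After increasing $\kappa$, the following assertions
hold.
\begin{itemize}
\item[(i)] For every $h\ge2$ the exceptional points of degree
$\le d$ and absolute logarithmic height $\le h$ lie on a
hypersurface of degree $\le h^{\kappa}$ that does not contain $S$.
\item[(ii)] If $K=\Q$ and $S$ is open in $\P^N$, then only
$O(H^{N}(\log H)^{\kappa})$ of the $\asymp H^{N+1}$ points of
$S(\Q)$ of multiplicative height $\le H$ are exceptional.
\item[(iii)] For arbitrary $S$ the non-exceptional points are
Zariski dense in $S$.
\end{itemize}
\end{cor}

The exponent $N$ in (ii) is best possible (Section 3). We do not
compute $\kappa$, and we do not prove that the logarithmic factor
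can be removed.

In order to apply these results one has to know the persistent
points. Let $F$ be any field of characteristic zero and $A$ a
principally polarized abelian variety over $F$. Let $\Theta$ be a
theta divisor on $A$ over $F_a$ and $T=\varprojlim A[n]$ the full
Tate module, provided with the Weil pairing. We write $\Gamma(2)$
for the kernel of $\Sp(T)\to\Sp(A[2])$. We say that $A$ has
{\sl large Galois image} if the image of $\Gal(F)$ in $\Aut(T)$
contains $\Gamma(2)$.

The next lemma is a standard consequence of Mumford's theory of
theta groups \cite{Mumford}; compare \cite{MP} for points of order
$2$.

\begin{lem}
\label{theta} Let $k\ge2$. An effective divisor on $A$ over $F_a$
that is algebraically equivalent to $k\Theta$ contains no coset of
$A[k]$.
\end{lem}

Applying it to Galois orbits of torsion points, we obtain the
following statement. The use of Galois orbits in this subject goes
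back to Lang \cite{Lang}; monodromy is also the tool used in
\cite[Sect.~7]{PS}.

\begin{thm}
\label{orbit} Suppose that $A$ has large Galois image. Let $m\ge2$
and let $Z\subset A$ be a closed $F$-subvariety that lies, over
$F_a$, in an effective divisor algebraically equivalent to
$m\Theta$. If $Z(F_a)$ contains a point of order $n$, then $n$ has
no prime divisor $>m$ and is not divisible by $k^2$ for any
$k\ge m$. In particular, if $m=2$ then $n\le2$.
\end{thm}

Let $C$ be a smooth projective absolutely irreducible curve over
$F$. Two points $P,Q\in C(F_a)$ lie in the same {\sl torsion
packet} if the class of $P-Q$ has finite order (see \cite{BP}). A
packet is {\sl trivial} if it consists of one point.

\begin{cor}
\label{packets} Suppose that $C$ has genus $g\ge3$ and that its
jacobian has large Galois image. If $C$ is not hyperelliptic, then
all its torsion packets are trivial. If $C$ is hyperelliptic, then
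its only non-trivial torsion packet is the set of Weierstrass
points.
\end{cor}

Combining Corollaries \ref{count} and \ref{packets}, we get the
result on plane curves mentioned above.

\begin{cor}
\label{plane}
{\rm (i)} Let $\delta\ge4$ and $r=(\delta+1)(\delta+2)/2$. There
is a constant $\kappa$ such that all but
$O(H^{r-1}(\log H)^{\kappa})$ of the $(2H+1)^r$ ternary forms of
degree $\delta$ with integer coefficients in $[-H,H]$ define a
smooth curve all of whose torsion packets are trivial.

{\rm (ii)} Let $g\ge3$ and $r=2g+3$. There is a constant $\kappa$
such that, for all but $O(H^{r-1}(\log H)^{\kappa})$ of the
polynomials $f$ of degree $2g+2$ with integer coefficients in
$[-H,H]$, the curve $y^2=f(x)$ has genus $g$ and its only
non-trivial torsion packet is the set of Weierstrass points.
\end{cor}

\section{Proofs}

In the proof of Theorem \ref{main}, a {\sl coset} means a
translate of an abelian subvariety. We use the following case of
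\cite[Th.~1.1]{GGK}.

\begin{thm}[Gao--Ge--K\"uhne]
\label{uniform} Let $X$ be an irreducible closed subvariety of a
$g$-dimensional abelian variety over an algebraically closed field
of characteristic zero, and let $D$ be its degree with respect to
an ample line bundle. Then the torsion points on $X$ are covered
by at most $c(g,D)$ cosets contained in $X$, where $c(g,D)$
depends only on $g$ and $D$.
\end{thm}

In proving Theorem \ref{main} we may replace $S$ by a dense open
subset, because the complement lies on a fixed hypersurface that
does not contain $S$. We therefore assume that $S$ lies in a
standard affine chart $\Aff^N$ and that $\cA$ is a closed
subscheme of some $\P^M\times S$. Degrees of subvarieties of
$\cA_s$ refer to this embedding.

The following lemma is a version for families of a result of
Bogomolov \cite{Bogomolov}.

\begin{lem}
\label{degree} There is a constant $D$ such that $\deg B\le D$
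whenever $s\in S(K_a)$ and $a+B$ is maximal among the cosets
contained in $\cX_s$.
\end{lem}

\begin{proof}
Consider the closed subset
$$Y=\{(a,y)\in\cA\times_S\cA\mid a+jy\in\cX
\ \text{ for all integers } j\ge0\}.$$
The irreducible components of the fibers $Y_a$ of its first
projection have bounded degree, since $Y$ is of finite type. It
suffices to check that $B$ is a component of $Y_a$.

We may extend scalars to $\C$; this creates no new abelian
subvarieties. If $y\in Y_a(\C)$, then the Zariski closure $G$ of
$\{jy\mid j\ge0\}$ is an algebraic subgroup of $\cA_s$ with
$a+G\subset\cX_s$, and therefore $G\subset Y_a$. Thus $Y_a$ is a
union of algebraic subgroups. There are only countably many of
them, so every irreducible component of $Y_a$ lies in one of them
and hence is a component of it.

Clearly $B\subset Y_a$. A component $B'$ of $Y_a$ that contains
$B$ contains $0$, so it is an abelian subvariety. We have
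$a+B\subset a+B'\subset\cX_s$, and maximality gives $B=B'$.
\end{proof}

An abelian subvariety of dimension $b$ and degree $\nu$ has
Hilbert polynomial $\nu z^b/b!$. Hence the abelian subvarieties of
degree $\le D$ in the fibers of $\cA$ are parametrized by a
locally closed subscheme of finite type in the relative Hilbert
scheme. Let $S'$ be this subscheme with its reduced structure. The
complex fibers of $S'\to S$ are countable and therefore finite.
Shrinking $S$, we may assume that $S'\to S$ is finite and \'etale.
(It may be disconnected.)

Put $\cA'=\cA\times_SS'$ and $\cX'=\cX\times_SS'$, and let
$\cB\subset\cA'$ be the universal abelian subscheme. Since
$\cB\to S'$ is flat, the set
$$\cW=\{w\in\cA'_{s'}\mid s'\in S',\
w+\cB_{s'}\subset\cX'_{s'}\}$$
is closed in $\cA'$. For $n\ge1$ let
$$Z_n=\cW\cap\cA'[n].$$
Let $\Sigma_n\subset S(K_a)$ be the union of the images of those
irreducible components of $Z_n$ over $K_a$ whose dimension is less
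than $\dim S$.

\begin{lem}
\label{bezout} There is a constant $\kappa_1$ such that each
$\Sigma_n$ lies on a hypersurface of degree $\le(2n)^{\kappa_1}$
that does not contain $S$.
\end{lem}

\begin{proof}
We work over $K_a$. The degree of a locally closed subset of an
affine space means the sum of the degrees of the closures of its
irreducible components. It satisfies B\'ezout's inequality
$\deg(V_1\cap V_2)\le\deg V_1\cdot\deg V_2$, and the closure of a
linear projection of $V_1$ has degree at most $\deg V_1$
\cite{Heintz}.

Cut $\cA'$ into finitely many affine locally closed pieces and let
$U$ be their disjoint union, so that $U\to\cA'$ is a bijective
morphism. Embed $U$ into an affine space in such a way that the
first $N$ coordinates give the map to $S$. The set $\cW$, the zero
section, and the graphs of doubling and of addition on $\cA'$
define four closed subsets of $U$, $U$, $U^2$ and $U^3$
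respectively. Let $c\ge2$ bound their degrees.

The binary expansion of $n$ gives integers
$1=n_0,n_1,\dots,n_q=n$ with $q\le2\log_2n$ such that each $n_i$
with $i>0$ equals $n_{j(i)}+n_{k(i)}$ for some $j(i),k(i)<i$. Let
$V$ be the set of all $(a_0,\dots,a_q)\in U^{q+1}$ such that
$$a_0\in\cW,\qquad a_i=a_{j(i)}+a_{k(i)}\quad(1\le i\le q),
\qquad a_q=0.$$
It is an intersection of $q+2$ cylinders over the four sets above,
so $\deg V\le c^{q+2}$.

The morphism $a_0:V\to\cA'$ has image $Z_n$. Hence every
irreducible component of $Z_n$ is the closure of the image of an
irreducible component of $V$. The map $V\to S$ is a linear
projection. It follows that $\Sigma_n$ lies in a union of
irreducible varieties of dimension $<\dim S$ whose degrees add up
to at most $c^{q+2}$.

An irreducible variety of degree $\nu$ is cut out, as a set, by
hypersurfaces of degree $\le\nu$. If its dimension is less than
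$\dim S$, then one of them does not contain $S$. The union of the
hypersurfaces chosen in this way has degree at most
$c^{q+2}\le(2n)^{2\log_2c}$.
\end{proof}

\begin{lem}
\label{reduction} Let $L$ be a number field with $[L:\Q]\le e$.
Let $A$ be an abelian variety over $L$ of dimension $\le g$ with
good reduction at a place $v$ of residue characteristic $p$. Then
every torsion point in $A(L)$ has order at most $p^{(3g+1)e}$.
\end{lem}

\begin{proof}
By the Weil bound, the reduction of $A$ has at most
$(1+p^{e/2})^{2g}\le p^{3ge}$ rational points. The kernel of
reduction in $A(L_v)$ is the group $G_1$ of points of a formal
group. Let $G_i$ be the subgroup of points whose coordinates have
normalized valuation $\ge i$.

Each $G_i/G_{i+1}$ is killed by $p$. If $i>v(p)$, then the linear
term of multiplication by $p$ dominates the other terms on $G_i$,
so $G_i$ has no $p$-torsion. It has no prime-to-$p$ torsion
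either. Since $v(p)\le e$, the group $G_{e+1}$ is torsion-free,
and the torsion of $G_1$ is killed by $p^e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The number and the degrees of the irreducible components of
$\cX_s$ are bounded independently of $s$. By Theorem
\ref{uniform}, there is a constant $c_1$ such that the torsion
points of every $\cX_s$ are covered by at most $c_1$ cosets
contained in $\cX_s$. Discard the cosets that contain no torsion
point. Torsion points are dense in each of the remaining ones, so
their union is the Zariski closure $R_s$ of the set of torsion
points of $\cX_s$. In particular, $R_s$ has at most $c_1$
irreducible components, and all of them are cosets. Clearly $R_s$
is stable under $\Gal(K(s))$.

Let $s$ be an exceptional point as in the statement and
$t\in\cX_s(K_a)$ a sporadic torsion point. Choose a maximal coset
$t+B\subset\cX_s$ through $t$. It lies in $R_s$, and by maximality
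it is a component of $R_s$. Hence it is defined over an extension
$L$ of $K(s)$ of degree $\le c_1$. We have
$$[L:\Q]\le e:=c_1d\,[K:\Q].$$

The abelian subvariety $B$ is also defined over $L$, and the image
of $t$ in $\cA_s/B$ is an $L$-rational torsion point. Let $n$ be
the order of this image. Good reduction passes to quotients, so
Lemma \ref{reduction} gives
$$n\le x^{(3g+1)e}.$$
Since $B(K_a)$ is divisible, $nt=nb$ for some torsion point
$b\in B(K_a)$. Put $w=t-b\in\cA_s[n]$. By Lemma \ref{degree}, the
pair $(s,B)$ is a point $s'$ of $S'$. Since $w+B=t+B$ lies in
$\cX_s$, we may view $w$ as a point of $Z_n$ over $s'$.

We claim that $s\in\Sigma_n$. Otherwise $w$ lies on a component of
$Z_n$ of dimension $\dim S$. As $\cA'[n]$ is smooth of pure
dimension $\dim S$, this is a connected component of $\cA'[n]$. So
$w$ extends, over an \'etale neighborhood of $s'$, to a torsion
section that lies in $\cW$. After refining the neighborhood, $b$
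extends to a torsion section of $\cB$. By the definition of $\cW$,
the sum of these two sections lies in $\cX'$, and it passes
through $t$. Since $S'\to S$ is \'etale, $t$ is persistent. This
contradiction proves the claim.

It remains to take the union of the hypersurfaces of Lemma
\ref{bezout} for all $n\le x^{(3g+1)e}$. Its degree is bounded by
a fixed power of $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
(i) Let $\bar S$ be the closure of $S$ in $\P^N$. Choose a form
$\Phi$ with coefficients in the ring of integers $O_K$ that
vanishes on $\bar S\setminus S$ but not on $S$. Let $\cS$ be the
complement of $\Phi=0$ in the closure of $S$ in $\P^N_{O_K}$.
After multiplying $\Phi$ by a suitable positive integer, we may
assume that $\cA$ extends to an abelian scheme over $\cS$.

Let $s=(s_0:\dots:s_N)$ have degree $\le d$ and height
$h(s)\le h$. We may assume that $\Phi(s)\ne0$. For a place $v$ of
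$L=K(s)$ put
$$\lambda_v=[L_v:\Q_v]\,
\log\frac{\max_i|s_i|_v^{\deg\Phi}}{|\Phi(s)|_v},$$
where $|\cdot|_v$ extends the usual absolute value of $\Q_v$. By
the product formula, $\sum_v\lambda_v=[L:\Q]\deg(\Phi)h(s)$. The
archimedean terms are bounded from below and the other terms are
non-negative.

Let $v$ have residue characteristic $p$. If $\lambda_v=0$, then
$s$ extends to a $v$-integral point of $\cS$, and $\cA_s$ has good
reduction at $v$. Otherwise $\lambda_v\ge\log p$. Therefore the
sum of $\log p$ over the primes that lie below a place of bad
reduction is $O(h)$. By Chebyshev's estimate, $\cA_s$ has good
reduction above some prime $p\le c_2h$, where $c_2\ge1$ does not
depend on $s$ or $h$. Now apply Theorem \ref{main} with $x=c_2h$.

(ii) This follows from (i), because a non-zero polynomial of
degree $\nu$ in $r$ variables has at most $\nu(2H+1)^{r-1}$
integer zeros in $[-H,H]^r$. Here $r=N+1$.

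(iii) We may assume that $S$ is affine. Choose a finite surjective
morphism $\pi:S\to\Aff^{\dim S}$. For a suitable integer $n_0$,
the variety $S$, the finite morphism $\pi$ and the abelian scheme
$\cA$ extend over $O_K[1/n_0]$. The points of
$\pi^{-1}(\Z^{\dim S})$ are Zariski dense and have bounded degree.
They are integral outside $n_0$, so the corresponding fibers have
good reduction above a fixed prime $p\nmid n_0$. By Theorem
\ref{main}, the exceptional ones among them lie in a proper closed
subset of $S$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{theta}]
Let $E$ be such a divisor and $\mathcal L={\mathcal O}_A(E)$. The
theta group of $\mathcal L$ is an extension of $A[k]$ by
$F_a^{*}$, and it acts irreducibly on $H^0(A,\mathcal L)$
\cite[\S 1, Th.~2]{Mumford}. The sections that vanish on a given
coset of $A[k]$ form an invariant subspace. The bundle
$\mathcal L$ is the $k$-th power of an ample bundle and $k\ge2$,
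so it has no base points. Hence this subspace is proper, and
therefore it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbit}]
We first check that two points $t,t'$ of order $n$ with
$t'-t\in2A[n]$ are Galois conjugate. They lift to primitive
vectors $u,u'\in T$ with $u\equiv u'\bmod 2T$. Complete the common
image of $u$ and $u'$ to a symplectic basis of $T/2T$. Lift this
basis to two symplectic bases of $T$, one beginning with $u$ and
the other with $u'$. The automorphism that takes the first to the
second lies in $\Gamma(2)$ and sends $t$ to $t'$.

Now let $t\in Z(F_a)$ have order $n$, and let $E\supset Z$ be an
effective divisor algebraically equivalent to $m\Theta$. All
Galois conjugates of $t$ lie in $Z$ and hence in $E$.

Suppose that $k^2\mid n$ with $k\ge m$. Then $A[k]=(n/k)A[n]$, and
every prime divisor of $n$ divides $n/k$. So all points of
$t+A[k]$ have order $n$. Moreover, $A[k]\subset2A[n]$: this is
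clear for odd $k$, and for even $k$ the number $n/k$ is even. It
follows that $t+A[k]\subset E$. Thus the divisor $E+(k-m)\Theta$
contradicts Lemma \ref{theta}.

Suppose that $n$ has a prime divisor $\ell>m$. Then $\ell$ is odd,
and we have just seen that $\ell^2\nmid n$. All points of
$t+A[\ell]$ have order $n$, except for one point $t_0$ of order
$n/\ell$. Hence $E$ contains all of them except possibly $t_0$.
Let $\Theta'$ be a translate of $\Theta$ that passes through
$t_0$. Then $E+(\ell-m)\Theta'$ contains $t+A[\ell]$, which again
contradicts Lemma \ref{theta}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{packets}]
Let $J$ be the jacobian of $C$ and $Z\subset J$ the image of the
difference map $C\times C\to J$. It is defined over $F$. We claim
that $Z$ lies in an effective divisor algebraically equivalent to
$2\Theta$.

If $g\ge4$, then the gonality of $C$ over $F_a$ is at most
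$\lfloor(g+3)/2\rfloor\le g-1$. So there is a divisor $\Delta$ of
degree $g-1$ with $h^0(\Delta)\ge2$. Then $h^0(\Delta+P-Q)\ge1$
for all $P,Q$. This means that $Z$ lies in a translate of
$\Theta$, and we take twice this translate.

If $g=3$, then the push-forward of $C\times C$ under the
difference map is an effective divisor with support $Z$. Since
$-1$ acts trivially on the even cohomology of $J$, it has the same
cohomology class as the push-forward under the sum map. The latter
is twice a translate of $\Theta$. This proves the claim.

By Theorem \ref{orbit}, if $P\ne Q$ lie in one torsion packet,
then $2P$ is linearly equivalent to $2Q$. So $C$ is hyperelliptic
and $P,Q$ are Weierstrass points. Conversely, the Weierstrass
points of a hyperelliptic curve lie in one packet.
\end{proof}

\begin{proof}[Proof of Corollary \ref{plane}]
(i) Let $S\subset\P^{r-1}$ be the $\Q$-variety of smooth plane
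curves of degree $\delta$. Let $\cA$ be the relative jacobian of
the universal curve and $\cX\subset\cA$ the image of the
difference map.

By a theorem of Beauville \cite{Beauville}, the monodromy group of
this family is $\Sp_{2g}(\Z)$ for even $\delta$, and is the
stabilizer of a quadratic form modulo $2$ for odd $\delta$. In
both cases it contains the principal congruence subgroup of level
$2$, which is dense in $\Gamma(2)$. So the jacobian of the generic
curve over $\Q(S)$ has large Galois image. This curve is not
hyperelliptic. By Corollary \ref{packets}, the only torsion point
on the geometric generic fiber of $\cX$ is $0$.

Consequently, if the curve with parameter $s$ has a non-trivial
torsion packet, then $s$ is exceptional. By Corollary
\ref{count}(i), the forms in question that define such a curve or
a singular curve are zeros of one non-zero polynomial of degree
$O((\log H)^{\kappa})$ in $r$ variables. This gives the bound.

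(ii) We argue in the same way with the variety $S\subset\Aff^{r}$
of separable polynomials of degree $2g+2$. Its monodromy group
contains the principal congruence subgroup of level $2$ by a
theorem of A'Campo \cite{ACampo}. So all persistent points have
order at most $2$. If $s$ is not exceptional and $P\ne Q$ lie in
one packet, then $2P$ is linearly equivalent to $2Q$, and $P,Q$
are Weierstrass points.
\end{proof}

\section{Explicit examples}

First we show that the exponent in Corollary \ref{count}(ii)
cannot be lowered. Let $N\ge2$ and let $a,b$ be two of the
coordinates on $\Aff^N\subset\P^N$. Consider the elliptic scheme
$$y^2=x^3+ax+b^2$$
over the open set where its discriminant does not vanish, and let
$\cX$ be the section $(0,b)$. This section has order $2$ exactly
over the hyperplane $b=0$. Hence all points of $S$ on this
hyperplane are exceptional, and $\gg H^N$ of them are rational of
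height $\le H$.

Next, Corollary \ref{packets} applies to individual curves.
Landesman, Swaminathan, Tao and Xu \cite{LSTX} proved that for
every $g\ge3$ there are infinitely many trigonal curves of genus
$g$ over $\Q$ such that the image of $\Gal(\Q)$ in $\Aut(T)$ is
$\GSp_{2g}(\hat\Z)$. Zywina \cite{Zywina} proved that the plane
quartic
$$x^3y-x^2y^2+x^2z^2+xy^3-xyz^2-xz^3-y^4+y^3z-y^2z^2-yz^3=0$$
has the same property. This gives the following statement, whose
proof does not use Theorem \ref{uniform}.

\begin{prop}
For every $g\ge3$ there are infinitely many curves of genus $g$
over $\Q$ all of whose torsion packets are trivial. The quartic
above is one of them.
\end{prop}

The bound $g\ge3$ is sharp, since the six Weierstrass points of a
curve of genus $2$ lie in one packet.

For the jacobians of these curves one can also list all torsion
points on the theta divisor.

\begin{prop}
Let $A$ be a principally polarized abelian variety of dimension
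$g$ over a field $F$ of characteristic zero. Suppose that the
image of $\Gal(F)$ contains $\Sp(T)$. Then a symmetric theta
divisor $\Theta$ on $A$ contains exactly $2^{g-1}(2^g-1)$ torsion
points, and all of them lie in $A[2]$.
\end{prop}

\begin{proof}
The symmetric theta divisors are the translates $\Theta+a$ with
$a\in A[2]$. They correspond, compatibly with the Galois action,
to the quadratic forms on $A[2]$ that refine the Weil pairing
\cite[\S 2]{Mumford}. In particular, $\Theta$ is defined over
$F(A[2])$. Over this field $A$ has large Galois image. By Theorem
\ref{orbit}, all torsion points of $\Theta$ lie in $A[2]$.

A point $a\in A[2]$ lies on $\Theta$ if and only if
$0\in\Theta+a$. The $2^{g-1}(2^g-1)$ divisors that correspond to
odd quadratic forms have odd multiplicity at $0$, so they contain
$0$. The remaining ones are permuted transitively by $\Gal(F)$,
because $\Sp(A[2])$ is transitive on the even forms. If one of
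them contained $0$, then all of them would, and $2\Theta$ would
contain $A[2]$. This is impossible by Lemma \ref{theta}.
\end{proof}

\end{document}
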